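\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\ff}{\mathsf f}
\newcommand{\hh}{\mathsf h}
\newcommand{\II}{\mathsf I}
\newcommand{\GG}{\mathcal G}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Large deviations of nested free energies]{Large deviations of nested free energies on sparse random graphs}
\author{Claude}
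\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a full large deviation principle for the free energy of any finite spin system with real pair interactions on a random regular or sparse Erd\H{o}s--R\'enyi graph. The result extends, together with a law of large numbers, to nested free energies, in which maxima, minima and sums over spins alternate. On regular graphs we identify the rate function, and we show that lower deviations of the ordinary free energy are superexponentially unlikely.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_1\times\dots\times\Sigma_k$ be a product of finite sets, let $\psi:\Sigma^2\to\R$ be symmetric, and let $b:\Sigma\to\R$. For a graph $G$ on $N$ vertices and $\sigma=(\sigma^1,\dots,\sigma^k)\in\Sigma^N$, set
\[
Y_k(\sigma):=\sum_{vv'\in G}\psi(\sigma_v,\sigma_{v'})+\sum_v b(\sigma_v).
\]
Given $\zeta_1,\dots,\zeta_k\in[-\infty,\infty]\setminus\{0\}$, define
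\begin{equation}\label{e.nested}
Y_{\ell-1}(\sigma^1,\dots,\sigma^{\ell-1}):=\frac1{\zeta_\ell}\log\sum_{\sigma^\ell\in\Sigma_\ell^N}e^{\zeta_\ell Y_\ell(\sigma^1,\dots,\sigma^\ell)},
\qquad F_N(G):=\frac{Y_0}N,
\end{equation}
where the exponents $\pm\infty$ stand for a maximum and a minimum. We call $F_N$ a \emph{nested free energy}. For $k=1$ it is an ordinary free energy or ground state energy, such as the independence ratio or the density of a maximum cut. For $k\ge2$, the recursion is the one familiar from Ruelle cascades, but the exponents may have any signs and come in any order. This covers partially annealed systems with negative replica numbers \cite{DFM}, and games in which two players take turns assigning blocks of spins.

Suppose that $G$ is a sparse random graph. For $k=1$, the convergence of $F_N$ was proved under convexity assumptions in \cite{BGT,Ga,Sa}, and the limit was identified for a class of diluted Ising models in \cite{OAI}. Convergence for general $\psi$ and $k=1$ is the right-convergence problem discussed in \cite{HLS,Ga,BBS}.

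This paper concerns two questions that lie beyond that problem. The first is whether $F_N$ satisfies a large deviation principle, as is postulated in the physics literature \cite{Ri,PR}. Such principles are known for dense graphs \cite{CV} and for the local statistics of sparse graphs \cite{BC}, and the exponential rate of the probability of satisfiability is treated in \cite{BGT}. We know of no proof of a full principle even for the independence ratio or the maximum cut. The second question is whether $F_N$ converges when the exponents change sign. A minimizing player chooses among exponentially many environments for the opponent, so both questions call for lower bounds on the free energy that hold on exponentially rare events.

We answer both questions. The formulas involve two entropies, which we now define. Fix $d\ge3$. Let $\T$ be the $d$-regular tree, with a cyclic order on the half-edges at each vertex. Fix a half-edge $i_0$, belonging to a vertex $o$ and an edge $e_0$. The automorphisms that preserve the cyclic orders act simply transitively on half-edges. A \emph{process} is a random coloring of the half-edges, with finitely many colors, whose law is invariant under this group. Let $E_r$ consist of the half-edges of all edges at distance at most $r$ from $e_0$ in the line graph, and let $V_r$ be the union of the $d$ rotations of $E_r$ about $o$. With $H$ the Shannon entropy, we set, for a process $(U,X)$,
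\begin{equation}\label{e.f}
\ff_r(X|U):=H(X_{V_r}|U)-\frac d2H(X_{E_r}|U),\qquad \ff(X|U):=\inf_r\ff_r(X|U).
\end{equation}
This is the annealed entropy, or $f$-invariant, of \cite{Bo1,Bo2,BC,BBS}.

For the second entropy, we enrich the system with a field that pins all spins below a given level. Let $(\xi_i)$ be i.i.d.\ variables indexed by the half-edges, independent of $(U,X)$, with a fixed smooth density supported in $[0,1]$. Give heights to vertices and edges by $\varphi(o)=0$ and $\varphi(e)=\varphi(v)+\xi_i$ whenever $i$ is the half of $e$ at $v$. Write $X_v$ for the colors of the half-edges at $v$. Let $\mathcal F_t$ be the $\sigma$-field generated by $U$, $\xi$ and the $X_v$ with $\varphi(v)<t$, and set
\begin{equation}\label{e.h}
\hh(X|U):=H(X_o|\mathcal F_0),\qquad \II(X|U):=\hh(X|U)-\ff(X|U).
\end{equation}
We omit $U$ from the notation when it is the constant process, denoted by $*$. In Subsection~\ref{ss.values}, we associate with \eqref{e.nested} a number $v_F(W)$ for each process $W$ with $\ff(W)>-\infty$. It is given by $k$ nested variational problems involving only $\psi$, $b$, $(\zeta_\ell)$, $\ff$ and $\hh$.

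\begin{theorem}\label{t.main}
Let $G_N$ be a uniformly random $d$-regular graph, a $d$-regular configuration model, or an Erd\H{o}s--R\'enyi graph $G(N,\gamma/N)$ with $\gamma>0$. Then $F_N(G_N)$ converges in probability to a constant, and it satisfies a large deviation principle at speed $N$ with a good rate function. In the two regular cases, the limit is $v_F(*)$ and the rate function is the lower semicontinuous envelope of
\begin{equation}\label{e.rate}
a\mapsto\inf\{\II(W)\,:\,\ff(W)>-\infty,\ v_F(W)=a\}.
\end{equation}
\end{theorem}

Our plan has parallels with the work of Mourrat and Panchenko \cite{MP} on mixed $p$-spin models. They add an external field so that the derivative of the free energy in the interaction can be compared with its derivative in the field. They also fix the self-overlap, and optimize over it only at the end. Enrichment and constraints of this kind have since been used to solve non-convex mean-field models \cite{CIM,BM,CHI}. Here the whole local law of a configuration plays the role of the self-overlap. The pinning field yields a first-order differential inequality between the two terms of \eqref{e.f}, which we integrate along a straight line in Lemma~\ref{l.front}. Cascades and viscosity solutions are not needed.

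The main step is a counting result, Proposition~\ref{p.count}, which holds on every set of graphs whose probability is at least exponentially small. We use it much as one uses the counting lemma for dense graphs, together with an entropy increment argument in the spirit of \cite{Tao}. Several ingredients of its proof are borrowed. Conditioning on a random past goes back to \cite{Ki}, and is used on trees in \cite{AP}. A pinned region that advances as a front is the mechanism of spatial coupling \cite{KRU,GMU}. Moment bounds are combined with concentration in \cite{BBS,Sh}. Conditioning to reduce total correlation appears in \cite{Au}, and the use of many orthogonal replicas comes from \cite{Su,HS}.

When $k=1$ and the graph is regular, the two tails are very different. We view a $\Sigma$-valued process on vertices as a process that is constant around each vertex, and we write $\mathsf e(X):=\E[b(X_o)+\frac d2\psi(X_o,X_{o'})]$, where $o'$ is a neighbor of $o$.

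\begin{theorem}\label{t.tails}
Let $k=1$ and $\zeta_1=\beta\in(0,\infty]$, and let $G_N$ be regular as in Theorem~\ref{t.main}. Set $F_*:=\sup\{\mathsf e(X)+\hh(X)/\beta:\II(X)=0\}$, where $X$ ranges over $\Sigma$-valued processes on vertices. Then $F_N(G_N)\to F_*$ in probability and, for every $\delta>0$,
\begin{equation}\label{e.super}
\lim_{N\to\infty}\frac1N\log\P\big(F_N(G_N)\le F_*-\delta\big)=-\infty.
\end{equation}
Moreover,
\begin{equation}\label{e.moments}
\lim_{N\to\infty}\frac1{\lambda N}\log\E e^{\lambda NF_N(G_N)}=
\begin{cases}
F_*&\text{if }\lambda<0,\\
\sup_X\big(\mathsf e(X)+\hh(X)/\beta-\II(X)/\lambda\big)&\text{if }\lambda>0.
\end{cases}
\end{equation}
\end{theorem}

For the Sherrington--Kirkpatrick model, the analogue of the case $\lambda<0$ was conjectured in \cite{DFM} and proved in \cite{Ch} by Gaussian convexity.

As an application, we solve a two-level game. For signs $J$ on the edges and $\beta\in(0,\infty]$, let $F^J_N(G)$ be the free energy \eqref{e.nested}, with $k=1$ and $\zeta_1=\beta$, of the energy $\sum_{vv'\in G}J_{vv'}\sigma_v\sigma_{v'}$ on $\{\pm1\}^N$. It turns out that no choice of signs is more frustrated than a random one.

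\begin{corollary}\label{c.signs}
Let $G_N$ be regular as in Theorem~\ref{t.main}. With independent uniform signs, $F_N^J(G_N)$ converges in probability to a constant $F_{\rm sg}$. The minimum $\min_JF^J_N(G_N)$ has the same limit, and it satisfies \eqref{e.super} with $F_{\rm sg}$ in place of $F_*$.
\end{corollary}

\subsection*{Organization of the paper}
Section~\ref{s.count} states the counting result. We deduce Theorem~\ref{t.main} from it in Section~\ref{s.var}, and we prove it in Section~\ref{s.proof}. Theorem~\ref{t.tails} and Corollary~\ref{c.signs} are proved in Section~\ref{s.tails}.

\section{Counting formula}\label{s.count}

Let $\GG_N$ be the set of perfect matchings of the half-edges $\{1,\dots,N\}\times\Z_d$, with $dN$ even. A uniform element of $\GG_N$ is the configuration model. A \emph{renumbering} permutes the vertices and rotates the half-edges at each vertex. A \emph{switching} rematches the four halves of two edges. We write w.h.p.\ for ``with probability tending to one''.

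Let $G\in\GG_N$ and let $u$ be a coloring of its half-edges. For each half-edge $i$, there is a unique covering map $\T\to G$ that respects the cyclic orders and sends $i_0$ to $i$. The pullback of $u$ is the \emph{view} from $i$. The \emph{empirical law} of $(G,u)$ is the law of the view from a uniform half-edge. It is the law of a process, and these laws form a compact set for the weak topology.

The \emph{$r$-label} of $i$ is its view restricted to $E_r$. An arbitrary assignment $y$ of such labels to half-edges is \emph{consistent} at a vertex if the $d$ labels there come from one coloring of $V_r$. It is \emph{compatible} with an edge if the labels of the two halves are exchanged by the automorphism reversing $e_0$. Reading each label at $i_0$ turns $y$ into a coloring. Following paths from $i$ gives:
\begin{itemize}
\item[(L)] If $y$ is consistent and compatible within distance $r+1$ of $i$, then $y_i$ is the $r$-label of $i$ for this coloring.
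\end{itemize}
If $y$ is the $R$-labelling of some $(G^0,u)$, let $\Omega(y)$ be the set of matchings compatible with $y$. By (L), every $(G,u)$ with $G\in\Omega(y)$ has $R$-labelling $y$. We also regard $\Omega(y)$ as the set of these pairs.

Let $(U,X)$ be a process and $r\le R$. We call $(G,u,x)$ \emph{$\delta$-close} if the empirical law of $(u_{V_R},x_{V_r})$ is within $\delta$ of the law of $(U_{V_R},X_{V_r})$ in total variation. Set
\[
S_{R,r}:=H(U_{V_R},X_{V_r})-\frac d2H(U_{E_R},X_{E_r}).
\]
The following first moment computation is standard \cite{Bo1,BC}.

\begin{lemma}\label{l.annealed}
\emph{(a)} The number of $\delta$-close triples is $|\GG_N|\exp(N(S_{R,r}+o(1)))$, as $N\to\infty$ and then $\delta\to0$.

\emph{(b)} Let $y$ be the $R$-labelling of a pair $(G^0,u)$ whose empirical law tends to that of $U$. The renumberings of $\Omega(y)$ together contain $|\GG_N|e^{N\ff_R(U)+o(N)}$ pairs. For $G$ uniform in $\Omega(y)$ and $\delta>0$, the expected number of $x$ such that $(G,u,x)$ is $\delta$-close is at least $\exp(N(S_{R,r}-\ff_R(U))-o(N))$.
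\end{lemma}

\begin{proof}
Label each half-edge by its $R$-label for $u$ and its $r$-label for $x$. There are $\exp(NH(U_{V_R},X_{V_r})+o(N))$ consistent labellings with approximately the right frequencies at vertices. Suppose that each label occurs as often as its reversal, and an even number of times if it is its own reversal. By Stirling's formula, the fraction of matchings that are compatible is then $\exp(-\frac{dN}2H(U_{E_R},X_{E_r})+o(N))$. Otherwise the fraction is zero. This gives the upper bound in (a).

For the lower bound, we can meet the condition on the counts by changing $o(N)$ labels. By (L), each resulting pair of a labelling and a matching gives a close triple, and each triple arises $e^{o(N)}$ times. Part (b) is the same computation, first for $U$ alone and then with the labels of $u$ held fixed.
\end{proof}

By (a), $S_{R,r}$ is nonincreasing in both indices. Also, $S_{R,r}-\ff_R(U)\to\ff_r(X|U)$ as $R\to\infty$, by martingale convergence. Hence the infimum in \eqref{e.f} is a decreasing limit, and
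\begin{equation}\label{e.chain}
\ff(U,X)=\ff(U)+\ff(X|U).
\end{equation}

A \emph{family of law $U$} is a sequence $A=(A_N)$ of sets of pairs $(G,u)$, indexed by an infinite set of integers, with two properties: the empirical laws converge to the law of $U$ uniformly over $A_N$, and the \emph{volume}
\[
\vol A:=\lim_{N\to\infty}\frac1N\log\frac{|A_N|}{|\GG_N|}
\]
exists and is finite. We pass to subsequences freely. By Lemma~\ref{l.annealed},
\[
\gap A:=\ff(U)-\vol A\ge0,
\]
and if $\ff(U)>-\infty$, then there is a family of law $U$ and gap zero along any sequence. For each $R$, the distinct sets $\Omega(y)$ that meet $A_N$ are disjoint, and their total size is at most $|\GG_N|e^{N\ff_R(U)+o(N)}$. So one of them satisfies
\begin{equation}\label{e.dense}
|A_N\cap\Omega(y)|\ge e^{-N(\ff_R(U)-\vol A)-o(N)}|\Omega(y)|.
\end{equation}

A family $B$ of law $(U,X)$, possibly indexed by a subsequence, is a \emph{refinement of $A$ with excess $s$} if forgetting $x$ maps $B_N$ into $A_N$ with fibers of size at most $e^{Ns+o(N)}$, and $\vol B=\vol A+s$. In this case the image of $B$ has the same volume as $A$, and
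\begin{equation}\label{e.gap}
\gap B=\gap A+\ff(X|U)-s.
\end{equation}
A refinement of a refinement is a refinement, and the excesses add.

If a function $\Phi$ converges to a constant uniformly over $A_N$, we denote this constant by $\Phi(A)$. By compactness and the pigeonhole principle, a sequence of sets with finite volume contains a family of the same volume on which finitely many given bounded functions converge. We use this without further comment.

\begin{proposition}\label{p.count}
Let $A$ be a family of law $U$, and let $(U,X)$ be a process. Then $\II(X|U)\ge0$, and the following hold.
\begin{enumerate}
\item If a family $B$ of law $(U,X)$ projects into $A$, then $\vol B\le\vol A+\hh(X|U)$.
\item If $\II(X|U)=0$, then $A$ has a refinement of law $(U,X)$ and excess $\hh(X|U)$.
\item If $A$ has some refinement of law $(U,X)$, then it has one of excess $\hh(X|U)$.
\end{enumerate}
\end{proposition}

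It is essential that $A$ may have any finite volume in (2). Concentration of measure alone would only cover families of gap zero.

\section{Variational representation}\label{s.var}

Assuming Proposition~\ref{p.count}, we now prove Theorem~\ref{t.main}. We work with a class of functionals that is large enough for an induction.

\subsection{Functionals and their values}\label{ss.values}
A \emph{functional} is a function $\Phi(G,u)$ built in finitely many steps by the following rules.
\begin{itemize}
\item[(i)] The average over half-edges of $\phi(\text{view})$ is a functional, if $\phi$ depends on finitely many coordinates.
\item[(ii)] If $g$ is Lipschitz and $\Phi_1,\dots,\Phi_m$ are functionals, then so is $g(\Phi_1,\dots,\Phi_m)$.
\item[(iii)] If $\Phi(G,u,x)$ is a functional and $\zeta\in(0,\infty]$, then so is
\begin{equation}\label{e.soft}
\Phi'(G,u):=\frac1{\zeta N}\log\sum_xe^{\zeta N\Phi(G,u,x)}.
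\end{equation}
\end{itemize}
Every functional is bounded and invariant under renumbering. It changes by $O(1/N)$ under one switching or one change of color. The nested free energy $F_N$ is a functional. Indeed, negative exponents are obtained by changing signs with (ii). A spin in $\Z_q$ can be written as the sum of the colors of $d$ half-edges, which only shifts \eqref{e.soft} by a constant.

Let $U$ be a process with $\ff(U)>-\infty$. It may have coordinates on which $\Phi$ does not depend. We define $v_\Phi(U)$ to be $\E\phi(U)$ in case (i), and $g(v_{\Phi_1}(U),\dots,v_{\Phi_m}(U))$ in case (ii). In case (iii), we set $v_{\Phi'}(U):=M_0$, where
\begin{equation}\label{e.value}
M_\ep:=\sup_{\II(X,W|U)\le\ep}\Big(v_\Phi(U,X,W)+\frac{\hh(X,W|U)-\hh(W|U,X)}\zeta\Big).
\end{equation}
The supremum is over all processes $(U,X,W)$ extending $U$, where $X$ has the same colors as $x$ and $W$ has any finite set of colors.

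\subsection{Saturated families}
A family $A$ is \emph{$\ep$-saturated} if every refinement has gap at least $\gap A-\ep$. Since gaps are nonnegative, a family of gap zero is $0$-saturated. For $\ep>0$, every family has an $\ep$-saturated refinement: take one whose gap is within $\ep$ of the infimum. A refinement of an $\ep$-saturated family with the same gap is again $\ep$-saturated.

\begin{proposition}\label{p.value}
For every functional $\Phi$ there is $C_\Phi<\infty$ such that the following holds. If $\ep\in[0,1]$ and $A$ is an $\ep$-saturated family of law $U$ on which $\Phi$ converges, then
\[
|\Phi(A)-v_\Phi(U)|\le C_\Phi\sqrt\ep.
\]
\end{proposition}

The constant does not depend on $U$ or on its number of colors. This uniformity comes from the next lemma.

\begin{lemma}\label{l.conc}
Let $A,A'$ be families with the same law and index set, and with gaps at most $\ep$. If a functional $\Phi$ converges on both, then $|\Phi(A)-\Phi(A')|\le C\sqrt\ep$, where $C$ depends only on $\Phi$.
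\end{lemma}

\begin{proof}
Fix $R$, and choose $y,y'$ as in \eqref{e.dense} for $A,A'$. If a function $\Psi$ on $\Omega(y)$ changes by at most $1$ under each switching, then exposing the edges one at a time and using Azuma's inequality, as in \cite[Theorem~2.19]{Wo}, gives
\begin{equation}\label{e.azuma}
\P(|\Psi-\E\Psi|\ge t)\le2e^{-t^2/(C_dN)}
\end{equation}
under the uniform law. Thus $\Phi(A)$ is within $C(\ep+\ff_R(U)-\ff(U))^{1/2}+o(1)$ of the mean of $\Phi$ over $\Omega(y)$, and likewise for $A'$. After a renumbering, $y$ and $y'$ differ on $o(N)$ half-edges. Uniform elements of $\Omega(y)$ and $\Omega(y')$ can then be coupled to differ in $o(N)$ edges, so the two means differ by $o(1)$. Let $R\to\infty$.
\end{proof}

\subsection{Eliminating one sum}\label{ss.elim}
We prove Proposition~\ref{p.value} by induction. Rules (i) and (ii) are immediate. Assume the result for $\Phi$, and let $\Phi'$ be given by \eqref{e.soft}. Let $A$ be $\ep$-saturated of law $U$, with $\Phi'$ converging on it. We abbreviate $\mathsf s:=\hh(X,W|U)-\hh(W|U,X)$.

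\smallskip
\emph{Step 1.} We show that $\Phi'(A)\le M_\ep$. For each $(G,u)\in A_N$, sort the colorings $x$ into cells according to the empirical law and the value of $\Phi$, with a mesh tending slowly to zero. Keep the cell that contributes most to \eqref{e.soft}. The pigeonhole principle, applied to this cell and to the logarithm of its size, gives a refinement $B$ of $A$, of some law $(U,X)$ and excess $s$, such that
\begin{equation}\label{e.cell}
\Phi'(A)=\Phi(B)+s/\zeta.
\end{equation}
Let $B'$ be an $\ep'$-saturated refinement of $B$, of law $(U,X,W)$. By induction,
\[
\Phi(B)=\Phi(B')\le v_\Phi(U,X,W)+C_\Phi\sqrt{\ep'}.
\]
By Proposition~\ref{p.count}(3), $B$ has a refinement of this law with excess $\hh(W|U,X)$. Part (1) then gives $s+\hh(W|U,X)\le\hh(X,W|U)$, that is, $s\le\mathsf s$. By (3) applied to $A$, and \eqref{e.gap}, $A$ has a refinement with gap $\gap A-\II(X,W|U)$. Saturation forces $\II(X,W|U)\le\ep$. Let $\ep'\to0$.

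\smallskip
\emph{Step 2.} We show that $\Phi'(A)\ge M_0-C_\Phi\sqrt\ep$. Consider first any family $B$ of law $(U,X,W)$ projecting into a family $A'$, with $\Phi$ and $\Phi'$ converging on them. By (1), the image of $B$ under the map forgetting $w$ has volume at least $\vol B-\hh(W|U,X)$. Taking its largest fiber over $A'$, we get
\begin{equation}\label{e.fiber}
\Phi'(A')\ge\Phi(B)+\frac{\vol B-\vol A'-\hh(W|U,X)}\zeta.
\end{equation}
Now let $\II(X,W|U)=0$. By (2), $A$ has a refinement $B$ of law $(U,X,W)$ and excess $\hh(X,W|U)$. It has the same gap as $A$, so it is $\ep$-saturated. The claim follows from \eqref{e.fiber} and the induction hypothesis.

In particular, Steps 1 and 2 give $\Phi'(A)=M_0$ whenever $\gap A=0$.

\smallskip
\emph{Step 3.} We show that $M_\ep\le M_0+C\sqrt\ep+\ep/\zeta$. Let $\II(X,W|U)\le\ep$. Take a family $B$ of law $(U,X,W)$ and gap zero on which $\Phi$ and $\Phi'$ converge, and let $A'$ be its projection. By (1), $\gap A'\le\ep$. Since $\vol A'\le\ff(U)$, we also have $\vol B-\vol A'\ge\hh(X,W|U)-\ep$. Thus \eqref{e.fiber} gives
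\[
\Phi'(A')\ge v_\Phi(U,X,W)+(\mathsf s-\ep)/\zeta.
\]
Comparing $A'$ with a family of gap zero by Lemma~\ref{l.conc} gives $\Phi'(A')\le M_0+C\sqrt\ep$. This completes the proof of Proposition~\ref{p.value}.

\sm�allskip
When $\Phi$ is of type (i), Step 2 does not use saturation. In that case,
\begin{equation}\label{e.onesided}
\Phi'(A)\ge v_{\Phi'}(U)\quad\text{for every family $A$ of law $U$ on which $\Phi'$ converges.}
\end{equation}

\subsection{The configuration model}\label{ss.config}
Let $G_N$ be uniform in $\GG_N$, and let $u$ be an independent uniform coloring. The empirical law of $(G_N,u)$ converges in probability to that of the uniform i.i.d.\ process $U_0$. So any sequence of events with probability bounded below contains a family of law $U_0$ and gap zero. By Proposition~\ref{p.value}, $\Phi(G_N,u)\to v_\Phi(U_0)$ in probability for every functional. With a single color, $U_0=*$.

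For a functional of $G$ alone, we claim that
\begin{equation}\label{e.laplace}
\lim_{N\to\infty}\frac1N\log\E e^{N\Phi(G_N)}=\sup_{\ff(W)>-\infty}\big(v_\Phi(W)-\II(W)\big).
\end{equation}
The upper limit equals $\Phi(A)+\vol A$ for some family $A$ of uncolored graphs. Take an $\ep$-saturated refinement, of law $W$. Then $\Phi(A)\le v_\Phi(W)+C_\Phi\sqrt\ep$, and Proposition~\ref{p.count}(3) gives $\vol A+\hh(W)\le\ff(W)$. This proves the upper bound. Conversely, along any subsequence, take a family of law $W$ and gap zero on which $\Phi$ converges. The limit is $v_\Phi(W)$. By (1), the underlying graphs have volume at least $-\II(W)$. This proves \eqref{e.laplace}.

We apply \eqref{e.laplace} to $g(\Phi)$, for all bounded Lipschitz $g$. Since $v_{g(\Phi)}=g(v_\Phi)$, Bryc's inverse of Varadhan's lemma \cite[Section~4.4]{DZ} yields the large deviation principle, with the rate function given by \eqref{e.rate}. The variable $\Phi(G_N,u)$ also satisfies a large deviation principle, because the average over $u$ is, up to a constant, one more use of rule (iii) with $\zeta=1$.

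\subsection{Changing the ensemble}\label{ss.ensemble}
Let $j(G)$ be the number of loops and redundant parallel edges. For fixed $\delta>0$, the event $j(G_N)\ge\delta N$ is superexponentially unlikely, as one sees by exposing the edges in turn. If $1\le j(G)\le\delta N$ and $\delta$ is small, then at least $N/C$ switchings with a distant edge lower $j$ by one. Each graph results from at most $CN$ such switchings, since the two new edges are within distance one of each other. Hence
\[
\E[e^{N\Phi};\,j=m]\le C_1^m\,\E[e^{N\Phi};\,j=0]\qquad\text{for }m\le\delta N,
\]
with $C_1$ depending only on $d$ and $\Phi$. Since $\P(j=0)$ is bounded below, conditioning on simplicity changes neither \eqref{e.laplace} nor limits in probability. This covers uniform regular graphs.

For $G(N,\gamma/N)$, let $d$ be large and even. Keep each edge of the $d$-regular configuration model independently with a rational probability $p_d$, where $dp_d\to\gamma$. Retention can be read from the sum of two uniform colors in $\Z_q$. So the nested free energy of this graph is of the form $\Phi(G_N,u)$, and Subsection~\ref{ss.config} applies.

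The graph $G(N,\gamma/N)$ is obtained from a Poisson number of edges with independent uniform endpoints, by deleting loops and repetitions. Couple this Poisson number with the binomial number of retained edges, one summand at a time. Give each endpoint a uniform element of $\Z_d$, and redraw the half-edge if it has already been used. When there are at most $KN$ edges, each draw collides with probability at most $2K/d$, and each edge is a loop or a repetition with probability $O(K/N)$. Chernoff bounds give, for every $\delta>0$,
\[
\lim_{d\to\infty}\limsup_{N\to\infty}\frac1N\log\P(\text{the two graphs differ in more than $\delta N$ edges})=-\infty.
\]
One edge changes $F_N$ by at most $\|\psi\|_\infty/N$. Therefore the convergence in probability of $F_N$, and the convergence of $N^{-1}\log\E e^{Ng(F_N)}$ for bounded Lipschitz $g$, both pass to $G(N,\gamma/N)$. The same bound gives exponential tightness, and Bryc's lemma completes the proof of Theorem~\ref{t.main}.

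\section{Proof of the counting formula}\label{s.proof}

We prove part (1) of Proposition~\ref{p.count}, then deduce (3) from (2), and finally prove (2).

\subsection{Upper bound}
We first show that
\begin{equation}\label{e.fh}
\ff(X|U)\le\hh(X|U)\qquad\text{whenever }\ff(U)>-\infty.
\end{equation}
Define heights as before, but with increments $\lfloor m\xi_i\rfloor$, modulo $L$, and starting from a uniform height at $o$. This gives each vertex a position in $\{0,\dots,L-1\}$. Let $\Theta$ be the process that colors each half-edge by its increment and the position of its vertex. It is independent of $(U,X)$. Since $|V_r|-\frac d2|E_r|=d$, the number $\ff(\Theta)=dH(\lfloor m\xi_i\rfloor)-(\frac d2-1)\log L$ is finite.

Fix $\ep>0$ and a large ball about $o$. Consider the conditional law of $X_o$ given $(U,\Theta)$ on the ball, and given $X$ at those vertices of the ball whose position is strictly smaller than that of $o$. As $L\to\infty$ and then $m\to\infty$, these vertices are w.h.p.\ the vertices of the ball with $\varphi<0$. By martingale convergence, we can therefore make the conditional entropy less than $\hh(X|U)+\ep$. Mixing slightly with the uniform law gives a strictly positive kernel $p$, equivariant under rotations, with $-\E\log p(X_o|\cdot)<\hh(X|U)+\ep$.

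Now let $(G,u,\theta)$ be any finite colored graph. Define the position of a vertex as the smallest one recorded on its half-edges. Then $\prod_vp(x_v|\cdot)$ is a probability measure on colorings $x$, because each $x_v$ is predicted from vertices of smaller position. Hence at most $e^{N(\hh(X|U)+\ep)}$ colorings $x$ give an empirical law near that of $(U,\Theta,X)$. Lemma~\ref{l.annealed} yields $\ff(U,\Theta,X)\le\ff(U,\Theta)+\hh(X|U)+\ep$. By independence, $\ff(\Theta)$ cancels, and \eqref{e.fh} follows.

Let $B$ project into $A$. By H\"older's inequality, the $k$-fold fiber product of $B$ over $A$ has volume at least $k\vol B-(k-1)\vol A$. It contains a family of at least that volume, with some law $(U,X^1,\dots,X^k)$ in which each $(U,X^\alpha)$ is distributed as $(U,X)$. By \eqref{e.chain}, \eqref{e.fh} and the subadditivity of entropy,
\[
k\vol B-(k-1)\vol A\le\ff(U)+\hh(X^1,\dots,X^k|U)\le\ff(U)+k\,\hh(X|U).
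\]
Letting $k\to\infty$ proves (1).

\subsection{The enriched entropy}
Let $\mathcal F_{-\infty}:=\bigcap_t\mathcal F_t$. Moving the root shifts all heights by a bounded amount, so this $\sigma$-field does not depend on the root.

\begin{lemma}\label{l.front}
For every $r$, we have $H(X_{V_r}|\mathcal F_{-\infty})-\frac d2H(X_{E_r}|\mathcal F_{-\infty})\ge\hh(X|U)$.
\end{lemma}

\begin{proof}
For a deterministic set $P$ of vertices, write $\mathsf H_V(P):=H(X_{V_r}|U,X_P)$ and $\mathsf H_E(P):=H(X_{E_r}|U,X_P)$. Since $E_r\subseteq V_r$, the monotonicity of mutual information gives
\begin{equation}\label{e.mi}
\mathsf H_V(P)-\mathsf H_V(P')\ge\mathsf H_E(P)-\mathsf H_E(P')\ge0\qquad\text{for }P\subseteq P'.
\end{equation}
Number the branches at $o$ so that $e_0$ leads to the first, and let $\xi_1,\dots,\xi_d$ be the increments at $o$. Let $P_a(t)$ be the set of vertices of branch $a$ with height less than $t$. Let $\bar P(t)$ be the set of vertices outside the first branch with height less than $t$. We give each branch its own field, and set
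\begin{align*}
\mathsf V_-(t_1,\dots,t_d)&:=\E\,\mathsf H_V\big(P_1(t_1)\cup\dots\cup P_d(t_d)\big),\\
\mathsf E(s,s')&:=\E\,\mathsf H_E\big(P_1(\xi_1+s)\cup\bar P(\xi_1+s')\big).
\end{align*}
Define $\mathsf V_+$ like $\mathsf V_-$, with $o$ added to the pinned set. In each variable, these functions are convolutions with the density of an independent increment: those at $o$ for $\mathsf V_\pm$, and the two on $e_0$ for $\mathsf E$. So they are smooth. By invariance, $\mathsf E$ is symmetric.

Take $T$ so large that $\mathsf V_+(T,\dots,T)=\mathsf E(T-1,T-1)=0$. Apply \eqref{e.mi} to $P=P_1(t)\cup\bar P(t)$ and $P'=P_1(t+\delta)\cup\bar P(t)$. Integrate over $t\in[-T,T]$, and substitute $s=t-\xi_1$ on the right side. Then take expectations, divide by $\delta$, and let $\delta\to0$. With $\pm$ the sign of $t$, we obtain
\[
-\int_{-T}^T\partial_1\mathsf V_\pm(t,\dots,t)\,dt\ \ge\ -\int_{-T}^{T-1}\partial_1\mathsf E(s,s)\,ds=\frac12\mathsf E(-T,-T).
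\]
The same bound holds for each of the $d$ partial derivatives. Moreover, $\mathsf V_-(0)-\mathsf V_+(0)=H(X_o|\mathcal F_0)$. Adding these contributions gives
\[
\mathsf V_-(-T,\dots,-T)\ge\hh(X|U)+\frac d2\mathsf E(-T,-T).
\]
Let $T\to\infty$, and use reverse martingale convergence.
\end{proof}

Let $X'$ be a conditionally independent copy of $X$ given $\mathcal F_{-\infty}$. Then $(U,X,X')$ is a process, and $(U,X')$ has the law of $(U,X)$. Write $\tilde U=(U,X)$, and suppose that $\ff(\tilde U)>-\infty$. Lemma~\ref{l.front} says that $\ff_r(X'|\tilde U,\xi)\ge\hh(X|U)$.

To remove $\xi$, discretize each $\xi_i$ into $2^m$ equally likely intervals, and call the result $\xi^{(m)}$. By Lemma~\ref{l.annealed}(a), adding $\xi^{(m)}$ to $\tilde U$ increases the number $S_{R,r}$ of the pair $(\tilde U,X')$ by at most $dm\log2$. By independence, it increases $\ff_R(\tilde U)$ by exactly this amount. Letting $R$ and then $m$ tend to infinity gives $\ff_r(X'|\tilde U)\ge\ff_r(X'|\tilde U,\xi)$. With \eqref{e.fh}, we conclude that
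\[
\hh(X|U)\le\ff(X'|U,X)\le\hh(X'|U,X)\le\hh(X'|U)=\hh(X|U).
\]
So $\II(X'|U,X)=0$.

This shows that (2) implies (3). Given a refinement of $A$ of law $(U,X)$, keep one element in each fiber. Apply (2) to this family and to the extension $X'$, and then forget $x$.

\subsection{Lower bound}
Assume that $\II(X|U)=0$, and write $\hh=\hh(X|U)$. It suffices to prove the following statement for all $r$ and $\delta>0$.
\begin{itemize}
\item[($\star$)] For infinitely many $N$, some $(G,u)\in A_N$ has at least $e^{N(\hh-\delta)}$ colorings $x$ for which the empirical law of $(u,x)_{V_r}$ is within $\delta$ of the law of $(U,X)_{V_r}$.
\end{itemize}
Indeed, if $(\star)$ holds for every family of law $U$, then the elements of $A_N$ without this property cannot make up half of $A_N$ infinitely often. We then let $r\to\infty$ and $\delta\to0$ slowly, and discard surplus colorings.

We will approximate a uniform element of $A_N$ by a graph built in a bounded number of rounds, with independent choices in each round. We then show that no round decreases the exponential growth rate of the number of colorings.

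\smallskip
\emph{Step 1: reduction to a fixed labelling.} Orient the edges of each element of $A_N$ arbitrarily, and record in $u$ whether each half-edge is a \emph{tail} or a \emph{head}. Pass to a family, and take $X$ to be conditionally independent of the orientation given the original $U$. This changes neither $\ff(X|U)$ nor $\hh$. So we may assume that $u$ carries an orientation.

Let $X^{(k)}$ consist of $k$ conditionally independent copies of $X$ given $U$. Then $\ff(X^{(k)}|U)=\hh(X^{(k)}|U)=k\hh$. Let $R=R_N$, choose $y$ as in \eqref{e.dense}, and set $\Omega:=\Omega(y)$ and $\mathcal E:=A_N\cap\Omega$. For $G\in\Omega$, let $Z^{(k)}_{r,\delta}(G)$ be the number of $k$-tuples of colorings that are $\delta$-close for the process $(U,X^{(k)})$ and the radii $(R,r)$. We omit the superscript when $k=1$.

The labels split the $n:=dN/2$ tails into classes $c$ of sizes $n_c$. We put a head in class $c$ if its reversed label is $c$. Then $\Omega$ is the set of class-preserving bijections from tails to heads. By Lemma~\ref{l.annealed}(b) and a diagonal argument, we can let $R_N\to\infty$ so slowly that:
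\begin{itemize}
\item there are at most $\log N$ classes, and $|\mathcal E|\ge e^{-Kn}|\Omega|$ for a constant $K$;
\item the renumberings of $\Omega$ together have volume $\ff(U)$;
\item for all $k,r,\delta$ and all large $N$, the mean of $Z^{(k)}_{r,\delta}$ over $\Omega$ is at least $e^{N(k\hh-\delta)}$.
\end{itemize}

We record two facts. First, the views of $u$ on $V_R$ are the same for all $G\in\Omega$. So if $G,G'\in\Omega$ differ in at most $\ep N$ edges, then
\begin{equation}\label{e.edit}
Z_{r,\delta+C_r\ep}(G')\ge Z_{r,\delta}(G).
\end{equation}
Second, for all $\ep,K'>0$, if $r$ is large and $\delta$ is small, then for large $N$,
\begin{equation}\label{e.upper}
\big|\{G\in\Omega:Z_{r,\delta}(G)>e^{N(\hh+\ep)}\}\big|\le e^{-K'N}|\Omega|.
\end{equation}
Otherwise, along a diagonal sequence, the renumberings of these sets would form a family that violates Proposition~\ref{p.count}(1). Both facts also hold for $X^{(k)}$.

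\smallskip
\emph{Step 2: building the graph in rounds.} An \emph{$(L,M)$-procedure} builds a partial matching in $L$ rounds. At the start of each round, a nonnegative matrix $Q$ is chosen as a function of the history, which may contain auxiliary randomness. It is supported on pairs of an unmatched tail $i$ and an unmatched head $j$ in the same class $c$, and it satisfies
\[
Q(i,j)\le M/n_c,\qquad\sum_jQ(i,j)\le1-1/M.
\]
Given the history, each tail $i$ independently proposes to $j$ with probability $Q(i,j)$, or else abstains. The proposals arrive at independent uniform times in $[0,1]$, and each head accepts the first one it receives.

\begin{lemma}\label{l.rounds}
For every $\ep>0$ there are $L,M$ such that, for large $N$, some $(L,M)$-procedure can be coupled with a uniform $G\in\mathcal E$ so that its output misses at most $\ep n$ edges of $G$ in expectation.
\end{lemma}

\begin{proof}
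Order the tails uniformly at random as $i_1,\dots,i_n$. Let $H_t$ be the entropy of $G(i_t)$ given the order and $G(i_1),\dots,G(i_{t-1})$. By symmetry, every later tail has the same conditional entropy given these data. In particular, $H_t$ is nonincreasing. With $\Lambda:=n^{-1}\sum_cn_c\log n_c$, we have
\[
H_1\le\Lambda,\qquad\sum_tH_t=\log|\mathcal E|\ge n\Lambda-(K+1)n.
\]
Hence $0\le\Lambda-H_t\le C_0:=(K+1)/\theta$ for $t\le(1-\theta)n$, where $\theta>0$ is small.

Split these indices into $L$ consecutive blocks of size at most $\lceil n/L\rceil$. Condition on the order and on the values of $G$ on the earlier blocks. Let $Q^0(i,\cdot)$ be the conditional law of $G(i)$ for $i$ in the current block. The relative entropy of the joint law on the block with respect to $\prod_iQ^0(i,\cdot)$ has expectation at most $\lceil n/L\rceil$ times the decrease of $H_t$ across the block. These bounds sum to at most $C_0\lceil n/L\rceil$.

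Marton's inequality \cite{Ma} states that a law with relative entropy $D$ with respect to a product law on $m$ coordinates can be coupled with it at expected Hamming distance at most $\sqrt{mD/2}$. Block by block, we can thus draw conditionally independent proposals with laws $Q^0(i,\cdot)$ so that at most $(C_0n\lceil n/L\rceil)^{1/2}$ of them differ from $G$ in expectation. After each round, we add the values of $G$ on the block to the history.

Cancel a proposal if its head is already matched, or if $Q^0(i,j)>M/n_c$. Also cancel each proposal independently with probability $1/M$. This defines an $(L,M)$-procedure. For a given proposal, $\log(n_cQ^0(i,j))$ has mean at most $C_0$, and its negative part has mean at most $1$. So the second kind of cancellation has probability at most $(C_0+1)/\log M$. A correct proposal can only be blocked by an incorrect one, and each incorrect proposal blocks at most one correct proposal. The expected number of missed edges is therefore at most
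\[
\theta n+1+2(C_0n\lceil n/L\rceil)^{1/2}+n(C_0+1)/\log M+n/M.
\]
Choose $\theta$ small, and then $L$ and $M$ large.
\end{proof}

\emph{Step 3: the effect of one round.} Fix a history and its matrix $Q$, and set $q(j):=\sum_iQ(i,j)$. Let $\mathcal Z$ be a finite set, with a probability measure $\rho_c$ on it for each class. Consider a $\mathcal Z$-valued labelling $z$ of the half-edges such that, in each class, every value occurs equally often on unmatched tails and on unmatched heads. For $i$ in class $c$, let $\chi_a(i):=\1_{\{z_i=a\}}-\rho_c(a)$. The \emph{imbalance} of $z$ is
\begin{multline*}
\Delta(z):=\frac1n\sum_{a\in\mathcal Z}\bigg[\sum_c\Big|\sum_{i\in c}\chi_a(i)\Big|+\sum_j\Big|\sum_iQ(i,j)\chi_a(i)\Big|+\sum_i\Big|\sum_jQ(i,j)\chi_a(j)\Big|\\
+\sum_i\int_0^1\Big|\sum_jQ(i,j)e^{-sq(j)}\chi_a(j)\Big|\,ds\bigg],
\end{multline*}
where $i$ ranges over unmatched tails and $j$ over unmatched heads. Call an edge \emph{mismatched} if its halves have different labels. Let $p_0(z)$ be the probability that a uniform completion of the current matching within $\Omega$ creates no mismatched edge. Let $p_1(z)$ be the probability that one round, followed by a uniform completion, creates at most $\ep n$ of them.

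\begin{lemma}\label{l.round}
There is $\iota=\iota(\ep,M,|\mathcal Z|)>0$ such that, for large $N$, $\Delta(z)\le\iota$ implies $p_1(z)\ge e^{-\ep n}p_0(z)$.
\end{lemma}

\begin{proof}
In each class, merge the values with $\rho_c(a)<\theta$ into the most likely value. This does not increase $\Delta$ or decrease $p_0$, and it changes at most $2(\theta|\mathcal Z|+\iota)n$ unmatched labels. Fixing $\theta$ small, we may thus assume that $\rho(i):=\rho_c(z_i)\ge\theta$ for all $i$, provided that we bound from below the probability of having no mismatch at all. Below, $C$ depends only on $M$ and $\theta$.

Let $\tilde Q(i,j):=Q(i,j)\1_{\{z_i=z_j\}}/\rho(i)$, and note that
\[
(\tilde Q-Q)(i,j)=Q(i,j)\chi_{z_i}(j)/\rho(i)=Q(i,j)\chi_{z_j}(i)/\rho(j).
\]
At most $C\iota n$ rows of $\tilde Q$ have sum larger than $1$, and we replace them by zero. Writing $\tilde q$ for the resulting column sums, we have
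\begin{equation}\label{e.tilde}
\sum_j|\tilde q(j)-q(j)|+\sum_i\int_0^1\Big|\sum_j(\tilde Q-Q)(i,j)e^{-sq(j)}\Big|\,ds\le C\iota n.
\end{equation}

Run the round with $\tilde Q$, and let $D_i$ be the set of heads still available when $i$ arrives. Given that $i$ arrives at time $s$, an unmatched head $j$ of its class lies in $D_i$ with probability
\[
\prod_{i'\ne i}(1-s\tilde Q(i',j))=e^{-s\tilde q(j)}+O(1/n_c).
\]
The sum $(\tilde Q-Q)(i,D_i)$ over $j\in D_i$ depends on at most $n_c$ independent pairs of a time and a proposal, each with influence $O(1/n_c)$. So its conditional variance is $O(1/n_c)$. By \eqref{e.tilde},
\begin{equation}\label{e.fail}
\tilde\E\sum_i|(\tilde Q-Q)(i,D_i)|\le C\iota n+C\sum_c\sqrt{n_c}=C\iota n+o(n).
\end{equation}

Record only the arrival times and the accepted proposals. The likelihood ratio of the $\tilde Q$-round with respect to the $Q$-round is then a product over tails. A tail that gets matched contributes $1/\rho(i)$. Any other tail contributes
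\[
\frac{1-\tilde Q(i,D_i)}{1-Q(i,D_i)}\le\exp\big(M|(\tilde Q-Q)(i,D_i)|\big).
\]
The $\tilde Q$-round creates no mismatch. The probability that the subsequent completion creates none is a product of inverse multinomial coefficients, and is at least the product of $\rho(i)$ over the remaining tails. Applying Markov's inequality to \eqref{e.fail} and changing measure, we get
\[
p_1(z)\ge e^{-C\iota n-o(n)}\prod_i\rho(i).
\]
On the other hand, let $\hat\rho_c$ be the empirical law of $z$ on the unmatched tails of class $c$. Stirling's formula gives $p_0(z)\le e^{o(n)}\prod_i\hat\rho_c(z_i)$. By the first term of $\Delta$, this is at most $e^{C\iota n+o(n)}\prod_i\rho(i)$.
\end{proof}

\emph{Step 4: from expectations to high probability.} Fix an $(L,M)$-procedure. Let $G^l$ be an independent uniform completion of its output after $l$ rounds. Let $\mathcal A_l$ be the history at the start of round $l$, with $\mathcal A_0$ trivial. Consider the following statements, each of which is required for all $k,r,\delta$:
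\begin{align*}
(\mathrm E_l)\qquad&\E\big[Z^{(k)}_{r,\delta}(G^l)\,\big|\,\mathcal A_l\big]\ge e^{N(k\hh-\delta)}\quad\text{w.h.p.},\\
(\mathrm P_l)\qquad&Z^{(k)}_{r,\delta}(G^l)\ge e^{N(k\hh-\delta)}\quad\text{w.h.p.}
\end{align*}
Step 1 gives $(\mathrm E_0)$. We now show that $(\mathrm E_l)$ implies $(\mathrm P_l)$. In this step and the next, it suffices to reach the conclusion for $k=1$, since the argument applies equally to $X^{(k)}$ in place of $X$.

Fix $G\in\Omega$, and specify for each edge the round in which it is created, or that it is left to the completion. If $m_c$ edges of class $c$ are left, this scenario has probability at most
\[
\prod_c(M/n_c)^{n_c-m_c}/m_c!\le M^n/|\Omega|.
\]
Hence $\P(G^l=G)\le((L+1)M)^n/|\Omega|$.

Let $\ep\in(0,1)$. Take $K'$ large, and take $r$ and $\delta\le\ep$ as in \eqref{e.upper}. Since $Z_{r,\delta}\le e^{O(N)}$, the exceptional set in \eqref{e.upper} contributes w.h.p.\ at most $e^{-N}$ to the conditional expectation in $(\mathrm E_l)$. Therefore, w.h.p.,
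\begin{equation}\label{e.small}
\P\big(Z_{r,\delta}(G^l)\ge e^{N(\hh-2\ep)}\,\big|\,\mathcal A_l\big)\ge e^{-3\ep N}.
\end{equation}

The law of $G^l$ given $\mathcal A_l$ satisfies \eqref{e.azuma}, with another constant depending only on $d$. To see this, expose first the independent pairs of a time and a proposal, and then the completion. Changing one pair changes at most four edges of the partial matching, and the completions can then be coupled to differ by $O(1)$ switchings. So the martingale increments are bounded.

Apply this concentration bound to the switching distance from the set of graphs in \eqref{e.small}. We find that $G^l$ is w.h.p.\ within $C\sqrt\ep N$ edges of that set. Now fix a radius $r_0$. We may assume that $r\ge r_0$, so that $Z_{r_0,\delta}\ge Z_{r,\delta}$. Using \eqref{e.edit} at radius $r_0$, and recalling that $\ep$ is arbitrary, we obtain $(\mathrm P_l)$.

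\smallskip
\emph{Step 5: $(\mathrm P_l)$ implies $(\mathrm E_{l+1})$.} Fix $r$ and $\delta$, and let $\ep$ be small in terms of them. To a coloring $x$ of $G^l$, associate the labelling $z$ that gives each tail its $r$-label and each head its reversed $r$-label. No edge of $G^l$ is mismatched. Let $\rho_c$ be the law of $X_{E_r}$ given $U_{E_R}=c$, chosen arbitrarily if this event is null. Define $\Delta$ using the matrix of round $l+1$, and let $\iota$ be given by Lemma~\ref{l.round}.

Take $r'\ge r$, $\delta'\le\ep$, and a tuple $(x^1,\dots,x^k)$ counted by $Z^{(k)}_{r',\delta'}(G^l)$. Write $\langle f,g\rangle_c$ for the average of $fg$ over all tails of class $c$. For $\alpha\ne\alpha'$, closeness in total variation and the conditional independence of the copies give
\[
\sum_c\frac{n_c}n\big|\langle\chi_a^\alpha,\chi_a^{\alpha'}\rangle_c\big|
\le4\delta'+2\,\E\big|\P(X_{E_r}=a|U)-\P(X_{E_r}=a|U_{E_R})\big|^2=4\delta'+o(1).
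\]
If $|w|\le M$, then choosing signs and using the Cauchy--Schwarz inequality gives
\[
\frac1k\sum_\alpha|\langle w,\chi^\alpha_a\rangle_c|\le M\Big(\frac1k+\frac1{k^2}\sum_{\alpha\ne\alpha'}|\langle\chi_a^\alpha,\chi_a^{\alpha'}\rangle_c|\Big)^{1/2}.
\]
The same bounds hold for heads. Each of the four terms of $\Delta$ is an average of quantities $|\langle w,\chi_a\rangle_c|$ with $|w|\le M$, in which class $c$ has weight at most $n_c/n$. By Jensen's inequality,
\[
\frac1k\sum_\alpha\Delta(z^\alpha)\le4M|\mathcal Z|\big(k^{-1}+4\delta'+o(1)\big)^{1/2}.
\]
For $k$ large and $\delta'$ small, every counted tuple thus has a coordinate with $\Delta\le\iota$.

Fix such a $k$. By \eqref{e.upper} and the density bound in Step 4, we can choose $r'$ and $\delta'$ so that also $Z_{r',\delta'}(G^l)\le e^{N(\hh+\ep/k)}$ w.h.p. By $(\mathrm P_l)$, the number of colorings counted by $Z_{r,\ep}(G^l)$ that satisfy $\Delta\le\iota$ is then w.h.p.\ at least
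\[
k^{-1}e^{N(k\hh-\ep)}e^{-(k-1)N(\hh+\ep/k)}\ge e^{N(\hh-3\ep)}.
\]

Let $\mathcal L$ be the set of labellings with $\Delta\le\iota$ that arise from a coloring counted by $Z_{r,\ep}(G)$, for some completion $G$ of the current matching. This set is $\mathcal A_{l+1}$-measurable. Averaging over the completion $G^l$ gives, w.h.p., $\sum_{z\in\mathcal L}p_0(z)\ge\frac12e^{N(\hh-3\ep)}$. By Lemma~\ref{l.round},
\[
\sum_{z\in\mathcal L}p_1(z)\ge\tfrac12e^{N(\hh-3\ep)-\ep n}.
\]
Suppose that $z\in\mathcal L$ has at most $\ep n$ mismatched edges in $G^{l+1}$. By (L), it agrees with the labelling of the corresponding coloring of $G^{l+1}$ outside $C_r\ep N$ half-edges. For $\ep$ small, this coloring is counted by $Z_{r,\delta}(G^{l+1})$, and it arises from at most $e^{\delta N/2}$ labellings. This proves $(\mathrm E_{l+1})$.

\smallskip
By induction, $(\mathrm P_L)$ holds for every $(L,M)$-procedure. Apply it to the procedure of Lemma~\ref{l.rounds}. With probability at least $1/2$, the graph $G^L$ contains all but $2\ep n$ edges of an element of $\mathcal E$. Since $\ep$ is arbitrary, \eqref{e.edit} gives $(\star)$. The proof of Proposition~\ref{p.count} is complete.

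\section{Proof of Theorem \ref{t.tails}}\label{s.tails}

By Subsection~\ref{ss.ensemble}, we may work with the configuration model. Let $X$ be a process on vertices. Colorings whose empirical laws tend to that of $X$ are constant around all but $o(N)$ vertices. Making them constant everywhere is an $e^{o(N)}$-to-one operation, so Proposition~\ref{p.count} applies to spin configurations.

\begin{proof}[Proof of Theorem~\ref{t.tails}]
Let $\II(X)=0$. Suppose that the event $F_N\le\mathsf e(X)+\hh(X)/\beta-\delta$ has probability at least $e^{-KN}$ for infinitely many $N$. It then defines a family. By Proposition~\ref{p.count}(2), some graphs in this family have $e^{N\hh(X)-o(N)}$ configurations of energy $N\mathsf e(X)+o(N)$, which is a contradiction. This proves \eqref{e.super}.

Next, let $A$ be any family of uncolored graphs on which $F=(F_N)$ converges. As in \eqref{e.cell}, it has a refinement of some law $X$ and excess $s$ with $F(A)=\mathsf e(X)+s/\beta$. Parts (1) and (3) of Proposition~\ref{p.count} give
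\begin{equation}\label{e.last}
F(A)\le\mathsf e(X)+\hh(X)/\beta,\qquad\vol A\le-\II(X).
\end{equation}
If $\vol A=0$, then $\II(X)=0$ and $F(A)\le F_*$. Together with \eqref{e.super}, this gives the convergence in probability, and the case $\lambda<0$ of \eqref{e.moments}.

For $\lambda>0$, the upper limit in \eqref{e.moments} equals $F(A)+(\vol A)/\lambda$ for some family $A$, so \eqref{e.last} gives the upper bound. Conversely, let $\ff(X)>-\infty$. Along any subsequence, take a family of law $X$ and gap zero, and let $A$ be its projection. By (1), $\vol A\ge-\II(X)$. Keeping one coloring for each graph gives a refinement of $A$. By (3), a subfamily of $A$ of the same volume satisfies $F_N\ge\mathsf e(X)+\hh(X)/\beta-o(1)$. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.signs}]
Write the sign of each edge as the product of signs $u$ on its two halves. Then $F^J_N(G)=\Phi'(G,u)$, where $\Phi'$ is obtained from a functional of type (i) by one use of rule (iii). By Subsection~\ref{ss.config}, the limit for uniform signs is $F_{\rm sg}:=v_{\Phi'}(U_0)$.

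Suppose that $\min_JF_N^J\le F_{\rm sg}-\delta$ with probability at least $e^{-KN}$, for infinitely many $N$. Choosing a minimizer for each such graph gives a family, of some law $U$, on which $\Phi'\le F_{\rm sg}-\delta$. A uniform i.i.d.\ process $X$ independent of $U$ satisfies $\II(X|U)=0$. By Proposition~\ref{p.count}(2), we can therefore add signs on the vertices and on the edges that, in the limiting law, are uniform, independent, and independent of $U$.

Multiply the sign $u$ of each half-edge by the new signs of its vertex and of its edge. This gauge transformation does not change $\Phi'$, and it produces a family of law $U_0$. That contradicts \eqref{e.onesided}, which proves the superexponential bound. The matching upper bound on $\min_JF^J_N$ follows by taking $J$ at random.
\end{proof}

\end{document}
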